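\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Fix}{\operatorname{Fix}}
\newcommand{\PH}{\operatorname{PH}}
\newcommand{\cF}{\mathcal F}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\NN}{\mathbb N}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\TT}{\mathbb T}

\title[Periodic points of partially hyperbolic maps]{Counting periodic points of partially hyperbolic diffeomorphisms with one-dimensional center}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Margulis-type asymptotics for every $C^2$ partially hyperbolic diffeomorphism with 1-dimensional center. The periodic points whose center exponent stays away from zero are counted by the hyperbolic measures of maximal entropy: a measure of period $d$ accounts for $(d+o(1))e^{nh}$ fixed points of $f^n$ when $d$ divides $n$, and these points equidistribute towards it. If the map and its inverse have mostly contracting center, in the sense of entropy, then the formula counts \emph{all} periodic points, for every parameter of a smooth monotone family outside a set of zero Hausdorff dimension.

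On 3-dimensional nilmanifolds other than the torus, it follows that for all those parameters either there are no periodic points at all, or $\#\Fix(f^n)\sim 2e^{nh}$.
\end{abstract}

\maketitle

\section{Introduction}

Periodic orbits offer the most direct way to gauge how complicated a dynamical system is. Let $\Fix(f^n)$ be the set of fixed points of $f^n$ and $h$ be the topological entropy of $f$. For a mixing Anosov diffeomorphism, $\#\Fix(f^n)$ is asymptotic to $e^{nh}$, and these points equidistribute towards the measure of maximal entropy (see \cite{Bow}). Margulis \cite{M} derived the corresponding count for Anosov flows from the mixing property of that measure.

Without uniform hyperbolicity, three questions arise. Is there still an asymptotic formula? What is the constant, when there are several measures of maximal entropy? Does the formula account for all periodic points, or only for the most hyperbolic ones?

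The last question belongs to a circle of problems of Smale, Bowen and Arnold, surveyed in \cite{Be}. Arbitrarily fast growth of $\#\Fix(f^n)$ is locally generic \cite{Kal}, also when there is just one neutral direction \cite{AST,Be}, whereas prevalent maps obey a stretched exponential bound \cite{KH}. The precise results concern orbits whose exponents are bounded away from zero. For surface diffeomorphisms there are lower bounds by Katok \cite{K}, Sarig \cite{S} and Buzzi \cite{Bu2}, and the growth rate was found by Burguet \cite{Bur}. The closest results to ours are the recent prime orbit theorems of Liao and Tong \cite{LT1,LT2}, also for smooth surface diffeomorphisms. In higher dimensions, symbolic dynamics yields lower bounds \cite{BO,Bu2}. We know of no earlier asymptotic formula for general partially hyperbolic diffeomorphisms, even when the center foliation is a circle bundle.

This paper treats partially hyperbolic diffeomorphisms with 1-dimensional center. We count the orbits with center exponent bounded away from zero for every such $C^2$ map, with no assumption of transitivity, dynamical coherence or spectral gap.

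To count the remaining orbits we use an idea of Ures, Viana and Yang \cite{UVY}. For accessible diffeomorphisms of circle bundles that are not of rotation type, they showed that every ergodic measure whose partial entropy along the unstable foliation equals $h$ has negative center exponent. Such maps therefore behave like the mostly contracting systems of \cite{BV}, with entropy in the place of volume. We show that this property makes weakly hyperbolic periodic orbits exponentially rare.

The general statements are in Section~\ref{s.results}. Here are two applications. A family $(f_\theta)$ is called \emph{monotone} if increasing $\theta$ pushes every point forward along the center direction. Every $C^\infty$ partially hyperbolic diffeomorphism that preserves an orientation of its center bundle belongs to such a family.

\begin{main}\label{main.nil}
Let $(f_\theta)$ be a monotone family of partially hyperbolic diffeomorphisms of a 3-dimensional nilmanifold $M\neq\TT^3$. For every $\theta$ outside a set of zero Hausdorff dimension, the map $f=f_\theta$ satisfies one of the following:
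\begin{itemize}
\item[(a)] it is conjugate to a rotation extension of an Anosov diffeomorphism, and has no periodic points;
\item[(b)] $\#\Fix(f^n)\sim 2e^{nh}$, and the points of $\Fix(f^n)$ equidistribute towards $(\mu^++\mu^-)/2$, where $\mu^\pm$ are the two ergodic measures of maximal entropy.
\end{itemize}
\end{main}

In case (b), summation gives a prime orbit theorem: the number of periodic orbits of period at most $n$ is asymptotic to $2e^{nh}/(n(1-e^{-h}))$.

\begin{main}\label{main.flow}
The time-one map of any transitive Anosov flow is in the closure of a $C^1$ open set $\cU$ with the following property. For every monotone family $(f_\theta)$ in $\cU$ and every $\theta$ outside a set of zero Hausdorff dimension, either all ergodic measures of maximal entropy of $f_\theta$ have zero center exponent, or $f_\theta$ satisfies conclusion (b) of Theorem~\ref{main.nil}.
\end{main}

\section{Statement of results}\label{s.results}

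\subsection{Objects}

Let $M$ be a closed connected manifold of dimension $D$. We write $\PH^r(M)$ for the set of $C^r$ diffeomorphisms $f$ with an invariant splitting $TM=E^s\oplus E^c\oplus E^u$ into non-trivial bundles, with $\dim E^c=1$, such that for some Riemannian metric
$$
\|Df(v^s)\|<\min\{1,\|Df(v^c)\|\}\le\max\{1,\|Df(v^c)\|\}<\|Df(v^u)\|
$$
for all unit vectors $v^*\in E^*_x$ and all $x\in M$. Put $E^{cs}=E^s\oplus E^c$, and let $\cF^u$ be the unstable foliation. The entropy $h$ is positive, and invariant probabilities with entropy $h$ are called \emph{maximal measures}.

The center exponent of an invariant probability $\mu$ is $\lambda^c(\mu)=\int\log\|Df|_{E^c}\|\,d\mu$. We identify a periodic orbit with the invariant probability it carries, and set
$$
\Fix_\chi(f^n)=\{p\in\Fix(f^n):|\lambda^c(p)|\ge\chi\}.
$$
If $f\in\PH^2(M)$, every ergodic maximal measure $\mu$ with $\lambda^c(\mu)\ne0$ is isomorphic to the product of a Bernoulli shift and a cyclic permutation \cite{BO,BCS}. The order $d(\mu)$ of the permutation is the \emph{period} of $\mu$. Put $d_n(\mu)=d(\mu)$ if $d(\mu)$ divides $n$, and $d_n(\mu)=0$ otherwise.

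Let $h^u_\mu(f)$ be the partial entropy of $\mu$ along $\cF^u$ (see \cite{LY,HHW,Ya}). We say that $f$ has \emph{$h$-mostly contracting center} if every ergodic $\mu$ with $h^u_\mu(f)=h$ has $\lambda^c(\mu)<0$.

We call $f$ \emph{nondegenerate} if there is $A>0$ such that, for all large $n$ and all $p\in\Fix(f^n)$, the eigenvalue $\omega$ of $Df^n$ on $E^c_p$ satisfies $|\omega-1|\ge e^{-An}$.

A \emph{monotone family} is a $C^\infty$ map $(\theta,x)\mapsto f_\theta(x)$, with $\theta$ in an open interval and $f_\theta\in\PH^\infty(M)$, such that:
\begin{itemize}
\item the center bundle of $f_\theta$ has an orientation that is preserved by $f_\theta$, and the oriented splitting is continuous in $\theta$;
\item the center component of the vector $\partial_\theta f_\theta(x)$ is always positive.
\end{itemize}
For example, suppose that $f\in\PH^\infty(M)$ preserves an orientation of $E^c$, and let $X_\theta$ be the flow of a smooth vector field with positive center component. Then $X_\theta\circ f$ is monotone for small $\theta$. Such perturbations are the tool in the closing lemma of Gan and Shi \cite{GS}.

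\subsection{Main results}

\begin{main}\label{main.count}
Let $f\in\PH^2(M)$ and $\chi>0$. There are finitely many ergodic maximal measures $\mu_1,\dots,\mu_k$, $k\ge0$, with $|\lambda^c(\mu_i)|\ge\chi$. If $|\lambda^c(\mu_i)|\ne\chi$ for all $i$, then
$$
e^{-nh}\sum_{p\in\Fix_\chi(f^n)}\delta_p-\sum_{i=1}^k d_n(\mu_i)\,\mu_i\longrightarrow0
$$
in the weak$^*$ topology. In particular, $\#\Fix_\chi(f^n)=\big(\sum_i d_n(\mu_i)+o(1)\big)e^{nh}$.
\end{main}

\begin{main}\label{main.all}~
\begin{itemize}
\item[(a)] Let $f\in\PH^\infty(M)$ be nondegenerate, and suppose that $f$ and $f^{-1}$ have $h$-mostly contracting center. Then $f$ has finitely many ergodic maximal measures $\mu_1,\dots,\mu_k$, all of them hyperbolic, and
$$
e^{-nh}\sum_{p\in\Fix(f^n)}\delta_p-\sum_{i=1}^k d_n(\mu_i)\,\mu_i\longrightarrow0.
$$
\item[(b)] In any monotone family, $f_\theta$ is nondegenerate for every $\theta$ outside a set of zero Hausdorff dimension.
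\end{itemize}
\end{main}

The condition on the center holds in the following three classes, whose maximal measures were studied in \cite{HHTU,UVY}, \cite{BFT} and \cite{MP}, respectively.

\begin{proposition}\label{p.examples}
Let $f\in\PH^2(M)$. Both $f$ and $f^{-1}$ have $h$-mostly contracting center in each of these cases:
\begin{itemize}
\item[(a)] $f$ is accessible, dynamically coherent and not of rotation type, and its center foliation is a circle bundle over a torus;
\item[(b)] $f$ is of flow type in the sense of \cite{BFT}, both strong foliations are minimal, and some ergodic maximal measure is hyperbolic;
\item[(c)] $\sup_\mu h^u_\mu(f)\ne\sup_\mu h^u_\mu(f^{-1})$.
\end{itemize}
\end{proposition}

Two limitations should be pointed out. Our method gives no error term. Also, we do not count the orbits with small center exponent when the mostly contracting condition fails.

Let us explain the proof of Theorem~\ref{main.count}. Finitely many homoclinic classes play the role of the skeletons of \cite{UVY}. In \cite{UVY} the maximal measures are described through reference measures lifted from the base of the bundle. Here there is no base, and we prove instead that inserting a periodic loop of length $m$ into an orbit changes the measure by the factor $e^{-mh}$, up to arbitrarily small errors (Proposition~\ref{p.gibbs}). This is a sharp form of Bowen's derivation of the Gibbs property from periodic measures, and has a symbolic relative in \cite{GP}. Margulis' mixing argument then yields the constant. Theorem~\ref{main.all} uses, in addition, Yomdin's theory, in the spirit of Burguet's periodic expansiveness \cite{Bur}.

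\section{Preliminaries}

Let $f\in\PH^2(M)$. The invariant bundles are H\"older, so we may use a H\"older metric that makes them orthogonal and keeps the defining inequalities. Then
$$
\varphi=\log\|Df|_{E^c}\|=\log\|Df|_{E^{cs}}\|
$$
is H\"older, and $f^{-1}$ contracts distances along unstable leaves by a factor $\tau<1$. Write $S_k=\sum_{j<k}\varphi\circ f^j$. The Bowen ball $B_n(x,\delta)$ consists of the $y$ with $d(f^kx,f^ky)<\delta$ for $0\le k\le n$. The letter $C$ denotes constants that do not depend on the number of iterates.

\subsection{Contracting blocks}

For $N\ge0$ and $\chi>0$ consider the compact set
$$
\Lambda(N,\chi)=\{x\in M: S_k(x)\le N-\chi k\text{ for all }k\ge0\}.
$$

\begin{lemma}\label{l.pliss}~
\begin{itemize}
\item[(a)] If $\sigma$ is an invariant probability with $\lambda^c(\sigma)\le-\chi$, and $0<a<\chi$, then $\sigma(\Lambda(0,a))\ge(\chi-a)/(\|\varphi\|_\infty+a)$.
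\item[(b)] Let $\mu$ be ergodic with $\lambda^c(\mu)<-a<0$, and let $\sigma_n\to\mu$ be invariant probabilities. Put $\Lambda=\Lambda(0,a)$ and $\Lambda'=\Lambda(1,a/2)$. For every open set $U$ and $m\ge0$,
$$
\liminf_n\sigma_n(U\cap\Lambda'\cap f^{-m}\Lambda')\ge\mu(U\cap\Lambda\cap f^{-m}\Lambda).
$$
\end{itemize}
\end{lemma}

\begin{proof}
By the maximal ergodic theorem, $\varphi+a$ has non-negative integral on the complement of $\Lambda(0,a)$. So its integral on $\Lambda(0,a)$ is at most $a-\chi$, which gives (a).

For (b), take $b>0$ with $\lambda^c(\mu)<-a-b$, and let $\psi_\ell=\max\{0,S_\ell/\ell+a+b\}$. Given $\gamma>0$, the ergodic theorem provides $\ell$ with $\int\psi_\ell\,d\mu<b\gamma$. The same inequality holds for $\sigma_n$ when $n$ is large. By the maximal inequality, all Birkhoff averages of $\psi_\ell$ are at most $b$ outside a set of $\sigma_n$-measure $\gamma$. Such points satisfy $S_k\le N-ak$ for all $k$, with $N=2\ell\|\varphi\|_\infty$. Thus $\sigma_n(\Lambda(N,a))\ge1-\gamma$.

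The set $O=\{x:S_k(x)<1-ak\text{ for }0\le k\le2N/a\}$ is open, contains $\Lambda$, and satisfies $O\cap\Lambda(N,a)\subset\Lambda'$. Hence
$$
\sigma_n(U\cap\Lambda'\cap f^{-m}\Lambda')\ge\sigma_n(U\cap O\cap f^{-m}O)-2\gamma.
$$
Let $n\to\infty$ and then $\gamma\to0$.
\end{proof}

By \cite[Theorem~5.5]{HPS} there is a continuous family of $C^1$ discs $\cW^{cs}(x)$, called \emph{plaques}, tangent to $E^{cs}_x$ at $x$, such that $f$ maps a uniform neighborhood of $x$ in $\cW^{cs}(x)$ into $\cW^{cs}(fx)$. Given $\beta>0$, the derivative of $f$ along $\cW^{cs}(x)$ has norm at most $e^{\varphi(x)+\beta}$ on a ball of uniform radius $\rho(\beta)$. By induction, if $y\in\cW^{cs}(x)$ is at distance $t$ from $x$ along the plaque, then
\begin{equation}\label{e.plaque}
te^{S_j(x)+\beta j}\le\rho(\beta)\ \text{ for } 0\le j\le k
\quad\Longrightarrow\quad d(f^kx,f^ky)\le te^{S_k(x)+\beta k}.
\end{equation}
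For $x\in\Lambda(N,\chi)$, let $W^s_{loc}(x)$ be the ball of radius $e^{-N}\rho(\chi/2)$ in $\cW^{cs}(x)$. Its points satisfy
\begin{equation}\label{e.stable}
d(f^kx,f^ky)\le te^{N-\chi k/2}\quad\text{for all }k\ge0.
\end{equation}
If $x'$ is close to $x$, the local unstable leaf of $x'$ cuts $W^s_{loc}(x)$ transversely, at a point with $t\le Cd(x,x')$.

\begin{lemma}\label{l.separation}
Given $N$ and $\chi$, there is $\delta>0$ such that the following holds. If $p,p'$ are periodic, the orbit of $p$ meets $\Lambda(N,\chi)$, and $d(f^kp,f^kp')\le\delta$ for all $k$, then $p=p'$.
\end{lemma}

\begin{proof}
We may assume $p\in\Lambda(N,\chi)$. The local unstable leaf of $p'$ cuts $W^s_{loc}(p)$ at a point $z$, and $d(f^kz,f^kp')\le C\delta$ for all $k\ge0$ by \eqref{e.stable}. For small $\delta$, expansion along unstable leaves forces $z=p'$. So the two periodic points are asymptotic, and hence equal.
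\end{proof}

By Lemmas~\ref{l.pliss}(a) and~\ref{l.separation}, the set $\{p\in\Fix(f^n):\lambda^c(p)\le-\chi\}$ is $(n,\delta)$-separated for some $\delta=\delta(\chi)$. In particular,
\begin{equation}\label{e.upper}
\#\{p\in\Fix(f^n):\lambda^c(p)\le-\chi\}\le e^{nh+o(n)}.
\end{equation}

\subsection{Homoclinic classes}

Consider the ergodic measures with negative center exponent. Two of them are \emph{homoclinically related} if there are positive measure sets, one for each, such that the unstable leaves through either set cut transversely the Pesin stable manifolds through the other. The following is contained in \cite[Proposition~2.11, Theorem~2.12, Corollary~3.3]{BCS}; part (c) is Katok's horseshoe theorem.

\begin{proposition}\label{p.bcs}~
\begin{itemize}
\item[(a)] This is an equivalence relation, and every class $H$ contains periodic orbits. Let $d(H)$ be the greatest common divisor of their periods.
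\item[(b)] Each class $H$ contains at most one maximal measure, and its period is $d(H)$.
\item[(c)] Let $\mu\in H$ have positive entropy. For every $\varepsilon>0$ and neighborhood $V$ of $\mu$, there is a basic set with entropy larger than $h_\mu(f)-\varepsilon$ whose ergodic measures all lie in $H\cap V$.
\end{itemize}
\end{proposition}

\begin{lemma}\label{l.classes}~
\begin{itemize}
\item[(a)] Given $N$ and $\chi$, there is $r>0$ such that all ergodic measures giving positive mass to the same set $\Lambda(N,\chi)\cap B(x,r)$ are in the same class. Only finitely many classes contain measures with $\lambda^c\le-\chi$.
\item[(b)] Let $p,p'\in\Lambda(1,a/2)$ be periodic points in the same class, and $U,U'$ be neighborhoods of them. Then there is $x\in U\cap\Lambda(2,a/4)$ with $f^\ell(x)\in U'$ for infinitely many $\ell>0$.
\end{itemize}
\end{lemma}

\begin{proof}
The first claim in (a) follows from the transverse intersections noted after \eqref{e.stable}. The second follows by covering $\Lambda(0,\chi/2)$ with finitely many small balls and using Lemma~\ref{l.pliss}(a).

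For (b), take $x_0\in\cF^u(p)$ in the stable manifold of the orbit of $p'$. Both periodic orbits have exponent at most $-a/2$, and $\varphi$ is H\"older. So there is $C$ with $S_k(f^jx_0)\le C-ak/2$ for all $j\in\ZZ$ and $k\ge0$. Let $x\in U$ be a backward iterate of $x_0$ so close to $p$ that $S_k(x)\le S_k(p)+1$ for $k\le4C/a$. For larger $k$ we have $S_k(x)\le-ak/4$. Hence $x\in\Lambda(2,a/4)$.
\end{proof}

\subsection{Partial entropy and pressure}

Part (a) below is from \cite{LY}, part (b) from \cite{HHW,Ya}, and part (c) is one half of the variational principle for unstable pressure \cite[Theorem~A]{HWZ}.

\begin{proposition}\label{p.partial}~
\begin{itemize}
\item[(a)] $h^u_\mu(f)\le h_\mu(f)$, with equality if $\mu$ is ergodic and $\lambda^c(\mu)\le0$.
\item[(b)] The function $\mu\mapsto h^u_\mu(f)$ is affine and upper semi-continuous.
\item[(c)] Put $P^u(q)=\sup_\mu\big(h^u_\mu(f)+q\lambda^c(\mu)\big)$. For every compact disc $\Delta$ in an unstable leaf and every $\varepsilon>0$,
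$$
\limsup_k\frac1k\log\sup_E\sum_{y\in E}e^{qS_k(y)}\le P^u(q),
$$
where $E$ runs over the subsets of $\Delta$ such that $f^k(E)$ is $\varepsilon$-separated along the leaf.
\end{itemize}
\end{proposition}

\section{Maps with $h$-mostly contracting center}\label{s.mostly}

This section shows that weakly hyperbolic periodic orbits have few distinct itineraries.

\begin{proposition}\label{p.weak}
If $f\in\PH^2(M)$ has $h$-mostly contracting center, then there are $\chi,\kappa>0$ such that:
\begin{itemize}
\item[(a)] no ergodic maximal measure has center exponent in $[-\chi,0]$;
\item[(b)] for every $\delta>0$ and all large $n$, the set $\{p\in\Fix(f^n):-\chi\le\lambda^c(p)\le0\}$ is covered by at most $e^{n(h-\kappa)}$ Bowen balls $B_n(\cdot,\delta)$.
\end{itemize}
\end{proposition}

We need two lemmas.

\begin{lemma}\label{l.gap}
There is $q>0$ with $P^u(q)<h$.
\end{lemma}

\begin{proof}
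Otherwise there are $q_j\downarrow0$ and invariant probabilities $\mu_j$ with
$$
h^u_{\mu_j}(f)+q_j\lambda^c(\mu_j)\ge h-q_j^2.
$$
Then $\lambda^c(\mu_j)\ge-q_j$ and $h^u_{\mu_j}(f)\to h$. By Proposition~\ref{p.partial}(b), the measures with $h^u_\mu(f)=h$ form a compact face of the set of invariant probabilities, and it contains the accumulation points of $(\mu_j)$. So the maximum of $\lambda^c$ on this face is non-negative. It is attained at an extreme point, which is ergodic. This contradicts the hypothesis.
\end{proof}

Fix such a $q$, and a number $P$ with $P^u(q)<P<h$. Let $\Delta(x)$ be the closed unit ball around $x$ in $\cF^u(x)$. Define
$$
Z_n(x)=\sup\Big\{\sum_{y\in E}e^{qS_n(y)}:E\subset\Delta(x),\ f^n(E)\text{ is $1$-separated along the leaf}\Big\},
$$
and let $E_n(x)$ be one of these sets $E$ that is maximal for inclusion. The discs $\Delta(f^ny)$, $y\in E_n(x)$, cover $f^n(\Delta(x))$. Since $\varphi$ is H\"older, there is $C_0$ such that $|S_n(y)-S_n(z)|\le C_0$ whenever $f^nz\in\Delta(f^ny)$.

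\begin{lemma}\label{l.uniform}
$\sup_xZ_n(x)\le Ce^{nP}$ for all $n$.
\end{lemma}

\begin{proof}
Grouping the points of a separated set according to the disc $\Delta(f^ky)$, $y\in E_k(x)$, that contains their $k$th iterate, we get
\begin{equation}\label{e.sub}
Z_n(x)\le e^{qC_0}Z_k(x)\sup Z_{n-k}\quad\text{for }1\le k\le n.
\end{equation}
Given $x$, apply Proposition~\ref{p.partial}(c) to the disc of radius $2$ around $x$, with $\varepsilon=1/2$. There is $k\ge1$ for which the corresponding sums are smaller than $\frac12e^{kP-qC_0}$. By continuity of $\cF^u$, it follows that $Z_k(x')\le e^{kP-qC_0}$ for all $x'$ near $x$. By compactness, every point of $M$ satisfies this inequality for some $k$ in a fixed finite set. The lemma now follows from \eqref{e.sub} by induction on $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p.weak}]
Choose $\chi,\beta,\kappa>0$ with $P+q\chi+2D\beta<h-\kappa$. If $\mu$ is an ergodic maximal measure with $\lambda^c(\mu)\le0$, then $h^u_\mu(f)=h$, and so $h+q\lambda^c(\mu)<P$. This gives $\lambda^c(\mu)<-\chi$, proving (a).

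Let $p\in\Fix(f^n)$ have $-\chi\le\lambda^c(p)\le0$. Let $j\in[0,n)$ maximize $S_j(p)$, and put $p_0=f^j(p)$. Since $S_n(p)\le0$, we have $S_k(p_0)\le0$ for $0\le k\le n$.

Fix an $e^{-2\beta n}$-dense set $X_n\subset M$ with at most $Ce^{2D\beta n}$ points, and let $x\in X_n$ be closest to $p_0$. Then $\Delta(x)$ cuts $\cW^{cs}(p_0)$ at a point $z$, at distance at most $Ce^{-2\beta n}$ from $p_0$. For large $n$, \eqref{e.plaque} gives
$$
d(f^kz,f^kp_0)\le Ce^{-\beta n}\quad\text{for }0\le k\le n,
$$
and hence $S_n(z)\ge-\chi n-1$. Take $y\in E_n(x)$ with $f^nz\in\Delta(f^ny)$. Then $S_n(y)\ge-\chi n-1-C_0$. By Lemma~\ref{l.uniform}, for each $x$ there are at most $Ce^{n(P+q\chi)}$ such points $y$.

Split each $\Delta(f^ny)$ into a bounded number of pieces of diameter less than $\delta/2$ along the leaf. If two periodic points give the same $j$, $x$ and $y$, and the same piece for $f^nz$, then their orbits stay $\delta$-close at all times. The number of choices is at most $Cn\,e^{n(P+q\chi+2D\beta)}$, which is less than $e^{n(h-\kappa)}$ for large $n$.
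\end{proof}

\section{Proof of Theorem~\ref{main.count}}

We treat negative center exponents, and then apply the result to $f^{-1}$. Given a parameter $a>0$, write
$$
\Lambda_j=\Lambda(j,2^{-j}a),\qquad j=0,1,2,3,
$$
so that $\Lambda_0\subset\Lambda_1\subset\Lambda_2\subset\Lambda_3$.

\subsection{Boxes and gluing}

Let $0<\eta\le1/10$. Around each point of $M$ take a chart with values in $\RR^{\dim E^u}\times\RR^{\dim E^{cs}}$, whose derivative at that point sends $E^u$ and $E^{cs}$ isometrically onto the two factors. Use the norm $|(v,w)|=\max\{|v|,|w|\}$. On a small enough domain, the chart distorts distances by a factor at most $2$, and the local unstable leaves and the plaques are graphs of $\eta$-Lipschitz maps over the first and the second factor, respectively.

A \emph{box} is an open ball $B$ of some radius $r$ in such a chart, whose concentric ball of radius $10r$ lies in the domain. Let $B^+$ be the closed concentric ball of radius $(1+4\eta)r$.

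Suppose that $y,y'$ are within $(1+\eta)r$ of the center of $B$, and let $z$ be the point where $\cW^{cs}(y)$ meets the local unstable leaf of $y'$. Let $t$ be the larger of the distances between the first coordinates of $z$ and $y$, and between the second coordinates of $z$ and $y'$. Then $t\le\eta(t+|y-y'|)$, so $t\le2.5\eta r$. Therefore
\begin{equation}\label{e.bracket}
z\text{ is within }(1+3.5\eta)r\text{ of the center of }B.
\end{equation}

The next result is a version of Katok's closing lemma that keeps track of positions.

\begin{lemma}\label{l.glue}
Given $a,\delta>0$, there is $r_0>0$ such that, for any boxes $B_i$, $i\in\ZZ/s\ZZ$, of radius less than $r_0$, there is $m_0$ with the following property. If
$$
x_i\in B_i\cap\Lambda_2,\qquad m_i\ge m_0,\qquad f^{m_i}(x_i)\in B_{i+1}\quad\text{for all }i,
$$
then there are $q_i\in B_i^+\cap\Lambda_3$ with $f^{m_i}(q_i)=q_{i+1}$ and $\sum_{k=0}^{m_i}d(f^kq_i,f^kx_i)\le\delta$.
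\end{lemma}

\begin{proof}
Let $r_i$ be the radius of $B_i$, and $\Sigma_i$ be the closed disc of radius $2r_i$ through the center of $B_i$, parallel to the second factor. For $w\in\Sigma_i$, let $W_i(w)$ be the piece of the unstable leaf of $w$ that is a graph over the closed ball of radius $5r_i$. If $r_0$ is small, it cuts $W^s_{loc}(x_i)$ at a unique point $z_i(w)$. This point is continuous in $w$ and lies over the ball of radius $2r_i$.

By \eqref{e.stable}, if $m_0$ is large then $f^{m_i}(z_i(w))$ is within $(1+\eta)r_{i+1}$ of the center of $B_{i+1}$. So it lies in $W_{i+1}(\Phi_i(w))$ for a continuous map $\Phi_i:\Sigma_i\to\Sigma_{i+1}$. Brouwer's theorem gives points $w_i$ with $\Phi_i(w_i)=w_{i+1}$ for all $i$. Put $z_i=z_i(w_i)$.

The map $f^{-m_i}$ contracts $W_{i+1}(w_{i+1})$ into the $C\tau^{m_i}$-neighborhood of $z_i$ in $W_i(w_i)$. Hence there are $q_i\in W_i(w_i)$ with $f^{m_i}(q_i)=q_{i+1}$. By \eqref{e.bracket}, applied to $x_i$ and $f^{m_{i-1}}(z_{i-1})$, we have $q_i\in B_i^+$ if $m_0$ is large. Comparing both orbits with that of $z_i$,
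$$
d(f^kq_i,f^kx_i)\le Cr_0\big(\tau^{m_i-k}+e^{-ak/8}\big)\quad\text{for }0\le k\le m_i.
$$
For small $r_0$ this gives the bound on the sum, and also $|S_k(q_i)-S_k(x_i)|\le1$. Thus $S_k(q_i)\le3-ak/4$ for $k\le m_i$. If $m_0\ge24/a$, then $S_{m_i}(q_i)\le-am_i/8$, and concatenating these bounds shows that $q_i\in\Lambda_3$.
\end{proof}

Fix $\delta\le1$ such that Lemma~\ref{l.separation} holds for $\Lambda_3$ with $2\delta$ in the place of $\delta$. Call a box $B$ \emph{small} if its radius is less than $r_0$ and $B^+$ is contained in a ball as in Lemma~\ref{l.classes}(a) for $\Lambda_3$.

\subsection{Weighted periodic measures}

Let $\mu$ be an ergodic maximal measure with $\lambda^c(\mu)<0$. Let $H$ be its class and $d=d(H)$, and take any $a\in(0,|\lambda^c(\mu)|)$. Define
$$
P_n(\chi)=\{p\in\Fix(f^n):p\in H,\ \lambda^c(p)\le-\chi\},
$$
which is empty unless $d$ divides $n$. The deviation of an orbit from $\mu$ is measured by
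$$
D_n(x)=\sup_\psi\Big|\sum_{k<n}\psi(f^kx)-n\int\psi\,d\mu\Big|,
$$
where $\psi$ runs over the $1$-Lipschitz functions with $|\psi|\le1$. So $D_n(x)/n$ is the distance from the empirical measure of $x$ to $\mu$, in a metric that induces the weak$^*$ topology. In particular $D_n/n\to0$ at $\mu$-almost every point. Note three further properties:
\begin{itemize}
\item $D_n$ is constant on each orbit in $\Fix(f^n)$;
\item $|D_n(x)-D_n(y)|\le\sum_{k<n}d(f^kx,f^ky)$;
\item adding $m$ iterates at either end of an orbit segment changes its deviation by at most $2m$.
\end{itemize}

For $\beta>0$ consider
$$
c(n)=\sum_{p\in P_n(a/8)}e^{-\beta D_n(p)}\quad\text{and}\quad
\sigma_n=\frac1{c(n)}\sum_{p\in P_n(a/8)}e^{-\beta D_n(p)}\delta_p.
$$
The weights force the invariant probabilities $\sigma_n$ to converge to $\mu$, even if other maximal measures can be approximated from inside $H$.

\begin{lemma}\label{l.weighted}
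As $n\to\infty$ in $d\NN$, we have $\frac1n\log c(n)\to h$ and $\sigma_n\to\mu$.
\end{lemma}

\begin{proof}
Let $\varepsilon>0$ be small. Proposition~\ref{p.bcs}(c) gives a basic set $\Gamma_0$ in $H$, with entropy larger than $h-\varepsilon$, such that $D_n\le2\varepsilon n$ on $\Gamma_0$ for large $n$. Choose finitely many periodic orbits in $H$ whose periods have greatest common divisor $d$. These orbits and $\Gamma_0$ are homoclinically related, so they lie in a single transitive basic set $\Gamma$ (see \cite{N}). All periodic orbits of $\Gamma$ are in $H$, so $\Gamma$ has period $d$.

Take $\gamma\in(0,\varepsilon)$ such that $\Gamma_0$ has $(n,3\gamma)$-separated subsets with at least $e^{n(h-\varepsilon)}$ points for all large $n$. By specification, there is $\ell\in d\NN$ such that, for large $n\in d\NN$, every orbit segment of length $n-\ell$ in $\Gamma$ is $\gamma$-shadowed by a point of $\Gamma\cap\Fix(f^n)$. This produces $e^{(n-\ell)(h-\varepsilon)}$ distinct points of $\Fix(f^n)$ in $H$ with $D_n\le4\varepsilon n$. They belong to $P_n(a/8)$ if $\varepsilon$ is small. Together with \eqref{e.upper}, this proves the first claim.

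By \eqref{e.upper} again, for any $t>0$ the points with $D_n\ge tn$ have total weight at most $e^{n(h-\beta t)+o(n)}$. This is negligible compared with $c(n)$, so $\sigma_n\to\mu$.
\end{proof}

It follows that, for each fixed $m\in d\NN$,
\begin{equation}\label{e.ratio}
\liminf_{n\in d\NN}\frac{c(n+m)}{c(n)}\le e^{mh}\le\limsup_{n\in d\NN}\frac{c(n+m)}{c(n)}.
\end{equation}

\subsection{Removing and inserting loops}

Let $B$ be a small box such that $A=B\cap\Lambda_0$ has positive $\mu$-measure. Such boxes exist by Lemma~\ref{l.pliss}(a). Every periodic point in $B^+\cap\Lambda_3$ belongs to $H$ and has exponent at most $-a/8$.

Let $B'$ be a small box, and take $m_0$ as in Lemma~\ref{l.glue} for all cycles of at most four boxes chosen from $B$ and $B'$. A \emph{link} from $B$ to $B'$ is a pair of orbit segments $(x_1,\ell_1)$ and $(x_2,\ell_2)$, with $\ell_1,\ell_2\ge m_0$ and
$$
x_1\in B\cap\Lambda_2,\quad f^{\ell_1}(x_1)\in B',\qquad x_2\in B'\cap\Lambda_2,\quad f^{\ell_2}(x_2)\in B.
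$$
If $B'=B$ we also allow the empty link, with $\ell_1=\ell_2=0$. Put $\ell=\ell_1+\ell_2$.

\begin{proposition}\label{p.gibbs}
Let $m\in d\NN$, $m\ge m_0$.
\begin{itemize}
\item[(a)] $e^{mh}\mu(A\cap f^{-m}A)\le\mu(B^+)\,\#\big(\Fix(f^m)\cap B^+\cap\Lambda_3\big)$.
\item[(b)] Given a link from $B$ to $B'$ and a set $Y\subset\Fix(f^m)\cap B'\cap\Lambda_1$, we have
$$
\mu(A)\,\#Y\le e^{(m+\ell)h}\mu(E),
$$
where $E$ is the closed set of all $x\in B^+\cap f^{-m-\ell}B^+$ such that $\sum_{k<m}d(f^{\ell_1+k}x,f^ky)\le1$ for some $y\in Y$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $A'=B\cap\Lambda_1$, and let $n\in d\NN$ be large.

(a) Let $q\in P_{n+m}(a/8)\cap A'\cap f^{-m}A'$. Close the segments $(q,m)$ and $(f^mq,n)$ separately, by Lemma~\ref{l.glue}. This gives
$$
y\in\Fix(f^m)\cap B^+\cap\Lambda_3\quad\text{and}\quad p\in P_n(a/8)\cap B^+,
$$
with $|D_{n+m}(q)-D_n(p)|\le2m+1$. Two points $q$ that give the same pair $(y,p)$ have $2\delta$-close orbits, so they coincide by Lemma~\ref{l.separation}. Summing the weights,
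$$
c(n+m)\,\sigma_{n+m}(A'\cap f^{-m}A')\le e^{\beta(2m+1)}\,\#\big(\Fix(f^m)\cap B^+\cap\Lambda_3\big)\,c(n)\,\sigma_n(B^+).
$$
Divide by $c(n)$, and let $n\to\infty$ along a sequence that realizes the upper limit in \eqref{e.ratio}. Use Lemma~\ref{l.pliss}(b) on the left, and the fact that $B^+$ is closed on the right. We obtain (a) up to the factor $e^{\beta(2m+1)}$. Now let $\beta\to0$.

(b) We may assume that $Y$ is non-empty; it is finite by \eqref{e.upper}. For $y\in Y$ and $p\in P_n(a/8)\cap A'$, apply Lemma~\ref{l.glue} to the cycle
$$
(x_1,\ell_1),\quad(y,m),\quad(x_2,\ell_2),\quad(p,n),
$$
omitting the link if it is empty. The initial point $q$ of the resulting orbit belongs to $P_{n+m+\ell}(a/8)\cap E$. Such points $p$ exist for large $n$, by Lemmas~\ref{l.weighted} and~\ref{l.pliss}(b), so $d$ divides $m+\ell$. Moreover, $|D_{n+m+\ell}(q)-D_n(p)|\le2(m+\ell)+1$, and $q$ determines $(y,p)$ by Lemma~\ref{l.separation}. Hence
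$$
\#Y\,c(n)\,\sigma_n(A')\le e^{\beta(2m+2\ell+1)}\,c(n+m+\ell)\,\sigma_{n+m+\ell}(E).
$$
Conclude as before, using the lower limit in \eqref{e.ratio} with $m+\ell$ in the place of $m$.
\end{proof}

\subsection{Most periodic points are typical}

\begin{lemma}\label{l.typical}
For all $\chi,t>0$, we have $\#\{p\in P_m(\chi):D_m(p)\ge tm\}=o(e^{mh})$.
\end{lemma}

\begin{proof}
The statement does not involve $a$, so we may take $a\le\chi/2$. The set $T_m$ in the statement is invariant. By Lemma~\ref{l.pliss}(a), a proportion of it that is bounded away from zero lies in $\Lambda_0$. Cover $\Lambda_0$ by finitely many small boxes $B'$. It suffices to bound $Y=T_m\cap\Lambda_0\cap B'$ for each of them.

We may assume that $B'\cap\Lambda_0$ contains some periodic point of $H$. The box $B$ contains a periodic point of $H$ in $\Lambda_1$, because $\sigma_n(B\cap\Lambda_1)>0$ for large $n$. So Lemma~\ref{l.classes}(b) provides a link from $B$ to $B'$, which does not depend on $m$. On the set $E$ of Proposition~\ref{p.gibbs}(b) we have $D_{m+\ell}\ge tm-2\ell-1$. By the ergodic theorem, $\mu(E)\to0$ as $m\to\infty$. Thus $\#Y=o(e^{mh})$.
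\end{proof}

\subsection{The constant}

\begin{proposition}\label{p.constant}
If $\chi>|\lambda^c(\mu)|$, then $\#P_m(\chi)=o(e^{mh})$. If $0<\chi<|\lambda^c(\mu)|$, then $e^{-mh}\sum_{p\in P_m(\chi)}\delta_p\to d\,\mu$ as $m\to\infty$ in $d\NN$.
\end{proposition}

\begin{proof}
If $\lambda^c(p)$ differs from $\lambda^c(\mu)$ by a definite amount, then $D_m(p)\ge tm$ for a definite $t>0$. So Lemma~\ref{l.typical} gives the first claim, and shows that the second one does not depend on the value of $\chi$. We take $\chi=a/8$ and write $P_m=P_m(a/8)$.

Let $X_1,\dots,X_d$ be the sets of measure $1/d$ that are permuted cyclically by $f$, and on which $f^d$ is mixing. For any measurable set $F$,
\begin{equation}\label{e.mixing}
\lim_{m\in d\NN}\mu(F\cap f^{-m}F)=d\sum_j\mu(F\cap X_j)^2\le d\,\mu(F)^2.
\end{equation}
By Proposition~\ref{p.gibbs}(a) and \eqref{e.mixing}, the sequence $e^{-mh}\#P_m$ is bounded away from zero for large $m\in d\NN$. So Lemma~\ref{l.typical} implies that the uniform probability $\nu_m$ on $P_m$ converges to $\mu$. It remains to prove that $e^{-mh}\#P_m\to d$.

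Fix $\eta$ and a chart whose domain meets some $\Lambda_0\cap X_j$ in a set of positive measure. By the differentiation theorem for Radon measures in a normed space \cite[\S2.8--2.9]{F}, almost every $x$ in this set is a density point of it, and satisfies $\liminf_{r\to0}\mu(B(x,r))/r^D>0$. The latter implies that there are arbitrarily small $r$ with
$$
\mu\big(B(x,(1+5\eta)r)\big)\le(1+5\eta)^{D+1}\mu\big(B(x,r)\big).
$$
Hence there is a small box $B$ such that $A=B\cap\Lambda_0$ satisfies
\begin{equation}\label{e.goodbox}
0<\mu(B^+)\le K\mu(A\cap X_j),\qquad K=(1+5\eta)^{D+2}.
\end{equation}

Proposition~\ref{p.gibbs}(b), with the empty link and $Y=P_m\cap B\cap\Lambda_1$, gives
$$
\mu(A)\,\#P_m\,\nu_m(B\cap\Lambda_1)\le e^{mh}\mu(B^+\cap f^{-m}B^+),
$$
and Proposition~\ref{p.gibbs}(a) gives
$$
e^{mh}\mu(A\cap f^{-m}A)\le\mu(B^+)\,\#P_m\,\nu_m(B^+).
$$
We have $\liminf\nu_m(B\cap\Lambda_1)\ge\mu(A)$ by Lemma~\ref{l.pliss}(b), and $\limsup\nu_m(B^+)\le\mu(B^+)$. Using \eqref{e.mixing} and \eqref{e.goodbox},
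$$
dK^{-2}\le\liminf_{m\in d\NN}e^{-mh}\#P_m\le\limsup_{m\in d\NN}e^{-mh}\#P_m\le dK^2.
$$
Let $\eta\to0$.
\end{proof}

\subsection{Conclusion}

By Lemma~\ref{l.classes}(a), the ergodic measures with $\lambda^c\le-\chi$, periodic ones included, lie in finitely many classes. Each class has at most one maximal measure, which proves the finiteness claim. Proposition~\ref{p.constant} counts the periodic points in the classes that have one.

Now let $H$ be a class with no maximal measure, and define $P_n(\chi)$ as before. We claim that $\limsup\frac1n\log\#P_n(\chi)<h$. Otherwise, since these sets are invariant and $(n,\delta)$-separated, the uniform probabilities on them accumulate on a measure $\sigma$ with entropy $h$ (see \cite[proof of Theorem~8.6]{W}).

Let $L$ be the closure of $\bigcup_nP_n(\chi)\cap\Lambda(0,\chi/2)$. By Lemma~\ref{l.pliss}(a), $\sigma(L)>0$. So some ergodic component $\nu$ of $\sigma$ is a maximal measure with $\nu(L)>0$. Every ball centered in the support of $\nu|_L$ contains a periodic point of $H$ in $\Lambda(0,\chi/2)$. By Lemma~\ref{l.classes}(a), $\nu\in H$, a contradiction.

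Adding the contributions of all classes, for $f$ and for $f^{-1}$, we obtain Theorem~\ref{main.count}.

\section{Proof of Theorem~\ref{main.all}}

\subsection{Periodic points in a Bowen ball}

Embed $M$ in a Euclidean space. We use the following form of Yomdin's reparametrization theorem (see \cite{Y1,G} and \cite[Section~3]{Bu1}). If $f$ is $C^\infty$, then for all $r\ge1$ and $\varepsilon>0$ there are $\delta,C>0$ such that every $B_n(x,\delta)$ is covered by the images of at most $Ce^{\varepsilon n}$ maps $\xi:[0,1]^D\to M$ for which the derivatives of orders $1,\dots,r$ of $\xi$ and of $f^n\circ\xi$ are bounded by $1$.

\begin{lemma}\label{l.multiplicity}
Let $f\in\PH^\infty(M)$ be nondegenerate. For every $\varepsilon>0$ there are $\delta,C>0$ such that, for large $n$, every $B_n(x,\delta)$ contains at most $Ce^{(D+1)\varepsilon n}$ points of $\Fix(f^n)$.
\end{lemma}

\begin{proof}
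At each $p\in\Fix(f^n)$, the inverse of $Df^n-I$ has norm at most $Ce^{An}$. The second derivative of $f^n$ grows at most exponentially. So there is $A_1$ such that, for large $n$,
$$
|f^n(z)-z|\ge e^{-A_1n}|z-p|\quad\text{whenever } z\in M \text{ and } |z-p|\le e^{-A_1n}.
$$
Consequently, a connected subset of $M$ on which $|f^n(z)-z|<e^{-2A_1n}$ contains at most one point of $\Fix(f^n)$.

Apply Yomdin's theorem with $r>2A_1/\varepsilon$, and cut $[0,1]^D$ into at most $Ce^{D\varepsilon n}$ cubes of side at most $e^{-\varepsilon n}$. On each cube, $G=f^n\circ\xi-\xi$ is within $\gamma=Ce^{-r\varepsilon n}$ of a polynomial map $Q$ of degree less than $r$. The subset $\{|Q|\le\gamma\}$ of the cube contains the zeros of $G$. It is semi-algebraic of bounded complexity, so it has a bounded number of connected components. On each of them $|G|\le2\gamma<e^{-2A_1n}$ for large $n$. So the image under $\xi$ of each component contains at most one point of $\Fix(f^n)$.
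\end{proof}

We can now prove part (a). Take $\chi$ and $\kappa$ such that Proposition~\ref{p.weak} holds for both $f$ and $f^{-1}$. All ergodic maximal measures have $|\lambda^c|>\chi$. So they are finitely many, and Theorem~\ref{main.count} gives the required formula with $\Fix_\chi(f^n)$ in the place of $\Fix(f^n)$. By Proposition~\ref{p.weak}(b) and Lemma~\ref{l.multiplicity} with $(D+1)\varepsilon=\kappa/2$, applied to $f$ and $f^{-1}$,
$$
\#\big(\Fix(f^n)\setminus\Fix_\chi(f^n)\big)\le Ce^{n(h-\kappa/2)}
$$
for large $n$. This completes the proof of part (a).

\subsection{Monotone families}

It suffices to prove part (b) for $\theta$ in a compact interval $J$. All constants below are uniform on a neighborhood of $J$. Fix $r\ge2$, let $n$ be large, and consider
$$
\Omega_n=\{(\theta,x):f_\theta^n(x)=x\}.
$$
Near a point of $\Omega_n$, write $G(\theta,x)=f^n_\theta(x)-x$ in a chart. At that point, let $\omega$ be the center eigenvalue of $Df^n_\theta$, and $\alpha$ be the linear form that gives the center component of a vector. We have
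$$
\partial_\theta G=\sum_{j=1}^nDf_\theta^{n-j}\big(\partial_\theta f_\theta(f_\theta^{j-1}x)\big).
$$
Every term has positive center component, and that of the last term is bounded below. Thus
\begin{equation}\label{e.monotone}
\alpha(\partial_\theta G)\ge c>0\quad\text{and}\quad\alpha\circ\partial_xG=(\omega-1)\alpha.
\end{equation}

The restriction of $\partial_xG$ to $E^s\oplus E^u$ has a uniformly bounded inverse. With \eqref{e.monotone}, this shows that $DG$ is onto, and has a right inverse of norm at most $K^n$ for some constant $K$. Increasing $K$, the derivatives of $G$ up to order $r$ are bounded by $K^n$ on the ball of radius $K^{-n}$.

Rescale a ball of radius $K^{-3n}$ to unit size and apply the implicit function theorem. We find that $\Omega_n$ is a single arc in that ball, with bounded derivatives up to order $r$ after rescaling. Hence, for some $K_1$ depending on $r$, the set $\Omega_n\cap(J\times M)$ is covered by at most $K_1^n$ arcs $s\mapsto(\theta(s),x(s))\in\Omega_n$, $s\in[0,1]$, whose derivatives of orders $1,\dots,r$ are bounded by $1$. Differentiating $G=0$ along an arc and using \eqref{e.monotone},
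\begin{equation}\label{e.slope}
|\theta'(s)|\le C|\omega(s)-1|.
\end{equation}

We finish with Yomdin's estimate for near-critical values \cite{Y2}. Let $\gamma=e^{-An}$, and cut $[0,1]$ into intervals of length about $\gamma^{1/(r-1)}$. On each of them, $\theta'$ is within $C\gamma$ of a polynomial of degree at most $r-2$. By \eqref{e.slope}, the points of the interval with $|\omega-1|\le\gamma$ lie in at most $r$ subintervals on which $|\theta'|\le C\gamma$.

Let $\Theta_n(A)$ be the set of $\theta\in J$ such that some point of $\Fix(f_\theta^n)$ has $|\omega-1|\le e^{-An}$. We have shown that it is covered by $CK_1^n\gamma^{-1/(r-1)}$ intervals of length $C\gamma^{r/(r-1)}$. Given $t>1/r$, the series
$$
\sum_nK_1^n\,e^{-An(tr-1)/(r-1)}
$$
converges if $A$ is large. Then $\limsup_n\Theta_n(A)$ has zero $t$-dimensional Hausdorff measure. For every $A$, this set contains all the $\theta\in J$ for which $f_\theta$ fails to be nondegenerate. So these parameters form a set of dimension at most $1/r$. Since $r$ is arbitrary, the proof of Theorem~\ref{main.all} is complete.

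\section{Proofs of Theorems~\ref{main.nil} and~\ref{main.flow}}

We first check the mostly contracting condition.

\begin{proof}[Proof of Proposition~\ref{p.examples}]
The hypotheses are symmetric, so it suffices to consider $f$. Let $\mu$ be ergodic with $h^u_\mu(f)=h$. Then $\mu$ is a maximal measure, and we must show that $\lambda^c(\mu)<0$.

(a) By \cite[Proposition~3.10]{UVY}, a result of Tahzibi and Yang \cite{TY}, a maximal measure has partial entropy $h$ if and only if it is a $\nu$-Gibbs $u$-state, where $\nu$ is the maximal measure of the base. By \cite[Lemma~5.1]{UVY}, if $f$ is not of rotation type then every ergodic $\nu$-Gibbs $u$-state has negative center exponent.

(b) We use the following facts from \cite[Sections~3 and~5]{BFT}. There are exactly two ergodic maximal measures $\mu^-$ and $\mu^+$. They are Bernoulli, and $\lambda^c(\mu^-)<0<\lambda^c(\mu^+)$. Outside a set that is null for both, the unstable leaves carry fully supported measures $m^u$, quasi-invariant under center-stable holonomies. An ergodic measure has partial entropy $h$ if and only if its unstable conditionals are given by $m^u$.

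The last fact applies to $\mu$ and to $\mu^-$, and we run the Hopf argument. Choose the plaques inside the center-stable leaves. Some unstable disc contains a set of positive $m^u$-measure of points that lie in the basin of $\mu^-$ and in a block $\Lambda(0,a)$. Their local stable manifolds lie in that basin, and cut every nearby non-exceptional unstable disc in a set of positive $m^u$-measure. The support of $\mu$ is a union of unstable leaves, so it equals $M$ by minimality. Hence the basin of $\mu^-$ has positive $\mu$-measure, and $\mu=\mu^-$.

(c) If $\lambda^c(\mu)\ge0$, then Proposition~\ref{p.partial}(a) applied to $f^{-1}$ gives $h^u_\mu(f^{-1})=h$. Both suprema would then equal $h$.
\end{proof}

We now prove Theorem~\ref{main.nil}. By Theorem~\ref{main.all}(b), we may assume that $f=f_\theta$ is nondegenerate. Its center eigenvalues at periodic points are positive, so all its periodic points are hyperbolic. By \cite[Theorem~1 and Proposition~2.2]{UVY}, there are two cases:
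\begin{itemize}
\item $f$ is of rotation type, that is, conjugate to a rotation extension of an Anosov diffeomorphism. Such maps have no hyperbolic periodic points, so $f$ has no periodic points.
\item $f$ is as in Proposition~\ref{p.examples}(a), and has exactly two ergodic maximal measures $\mu^\pm$, with center exponents of opposite signs. The same holds for every iterate of $f$. So $\mu^\pm$ are ergodic for all iterates, and have period $1$. Theorem~\ref{main.all}(a) gives conclusion (b).
\end{itemize}

Finally we prove Theorem~\ref{main.flow}. By \cite[Section~3]{BFT}, the time-one map is in the closure of a $C^1$ open set $\cU$ whose $C^2$ elements are of flow type and have both strong foliations minimal. Suppose that $f_\theta\in\cU$ is nondegenerate and has a hyperbolic ergodic maximal measure. Then Proposition~\ref{p.examples}(b) applies, and the two ergodic maximal measures have period $1$ because they are Bernoulli. The conclusion follows from Theorem~\ref{main.all}.

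\end{document}
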